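\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\del}{\partial}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Global existence for stirred Navier-Stokes flows]{Global existence of the Navier-Stokes equations for stirred flows with arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the periodic incompressible Navier-Stokes equations at arbitrarily large Reynolds number. Given $R$, we construct one time independent body force, with finitely many Fourier modes, for which every initial datum of size at most $R$ gives a global smooth solution. This remains true after adding any further force of size at most $R$, including the smooth forces known to cause blow-up, and the solutions forget their initial data exponentially fast. The stirring force can be made arbitrarily small in the critical space $B^{-3}_{\infty,q}$ for any $q>2$. The proof lowers the Reynolds number by repeated homogenization until small data theory applies, and works in every dimension $d\geq2$.
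\end{abstract}
\maketitle

\section{Introduction}
An incompressible fluid of viscosity $\nu>0$, driven by a body force $F$, obeys the Navier-Stokes equations
\begin{gather}
\label{e:ns1}\del_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=F,\\
\label{e:ns2}\nabla\cdot u=0.
\end{gather}
In three dimensions it is not known whether smooth solutions with $F=0$ stay smooth. With a smooth force they can blow up \cite{openai,leiren}.

The general existence theorems need smallness. Iyer \cite{iyer} proves global existence on the torus when the Reynolds number, measured in a H\"older norm, is small. Koch and Tataru \cite{kt} only need smallness in $\mathrm{BMO}^{-1}$. Special families of large data are also known to be global \cite{cg}, but these do not fill a ball of large radius.

For scalar equations, stirring is a known substitute for smallness. A well chosen flow enhances dissipation \cite{ckrz}, and prevents blow-up for all data in a prescribed ball \cite{kx,ixz}. For the Navier-Stokes equations, the results of this kind that we know all add a term depending on the solution: a Coriolis force \cite{bmn}, odd viscosity \cite{lls}, or a random or rough transport term \cite{fl,fhln,agresti}. The closest to our work is that of Agresti \cite{agresti}, who obtains global smooth solutions with high probability under a suitable transport noise. A body force is a weaker tool, since the flow it creates stretches vorticity, and is itself disturbed by the solution. Control theory does use body forces \cite{shirikyan}, but chooses them after the initial datum is known.

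In this paper we show that a steady body force, depending only on the size of the data, is enough. A weak flow on a very fine scale changes the viscosity and the nonlinearity seen by the larger scales (Section~\ref{s:eddy}). For a suitable flow the viscosity gains more than the nonlinearity, so that many such scales make the effective Reynolds number as small as we like (Section~\ref{s:decay}). We justify each step for the nonlinear problem, uniformly in time, and finish with a small Reynolds number estimate (Section~\ref{s:gexist}).

Several of the ideas have a long history. The eddy viscosity of a parity invariant flow was computed by formal expansions in \cite{df}. The first order term that parity removes is the subject of \cite{fss}, and the change in the nonlinearity appears in \cite{gvf}. Eliminating scales one at a time is the renormalization scheme of \cite{fns}, and for passive scalars rigorous iterated homogenization is carried out in \cite{bo,av}. Our norms are of the type used in \cite{leilin}. What is new here, to our knowledge, is a rigorous nonlinear reduction that can be iterated (Proposition~\ref{p:step}), and its consequence for regularity.

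\section{Notational conventions and description of results}
We work on $\T^d=(\mathbb{R}/2\pi\Z)^d$ with $d\geq2$. Velocities and forces are divergence free and have mean $0$. We write $P(\xi)$ for the orthogonal projection onto $\xi^\perp$, and $u\otimes v$ for the \emph{symmetrized} product $\frac12(u_iv_j+u_jv_i)$. If $u$ is defined on a time interval $I$ and has continuous Fourier coefficients, we set
\[
\norm{u}_s=\sum_{\xi\in\Z^d}\jap{\xi}^s\sup_{t\in I}|\hat u(\xi,t)|,\qquad\jap{\xi}=1+|\xi|.
\]
The same notation, without the supremum, is used for functions of $x$ alone. We have $\norm{u\otimes v}_s\leq\norm{u}_s\norm{v}_s$ for $s\geq0$, and
\begin{equation}\label{e:embed}
\norm{u_0}_2\leq C\norm{u_0}_{C^{d+2}},\qquad\norm{g}_0\leq C\sup_t\norm{g(t)}_{C^{d+2}}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{t:main}
Let $\nu,R,\delta>0$ and $q>2$. There exist a real, time independent trigonometric polynomial $f$ with $\norm{f}_{B^{-3}_{\infty,q}}\leq\delta$, and constants $M,\lambda>0$, with the following property. For all smooth $u_0$ and $g$ such that
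\[
\norm{u_0}_{C^{d+2}}\leq R,\qquad\sup_{t\geq0}\norm{g(t)}_{C^{d+2}}\leq R,
\]
the solution of \eqref{e:ns1}--\eqref{e:ns2} with initial data $u_0$ and force $F=f+g$ is smooth for all time. Moreover:
\begin{enumerate}
\item $\norm{u(t)}_{C^2}\leq M$ for $t\geq0$, and $\norm{u(t)}_{H^{-2}}\leq\delta$ for $t\geq\delta$.
\item Two such solutions with the same $g$ satisfy
\[
\norm{u(t)-\tilde u(t)}_{C^2}\leq Me^{-\lambda t}\norm{u_0-\tilde u_0}_{C^{d+2}}.
\]
If $g$ is independent of time, they all converge to one steady state.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{s:gexist}. We first comment on the statement.

\begin{remark}
The Reynolds number $R/\nu$ is unrestricted, and $f$ is chosen before $u_0$ and $g$. The second bound in (1) says that this one force removes the large scale motion of all these solutions in an arbitrarily short time.
\end{remark}

\begin{remark}
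The theorem suppresses singularities that really occur. The blow-up solution of \cite{openai,leiren} starts from rest and is compactly supported in space, so it can be rescaled and placed in $\T^3$. For large $R$, the divergence free, mean $0$ part of its force is an admissible $g$. The solution driven by $g$ blows up, while the one driven by $f+g$ does not.
\end{remark}

\begin{remark}
If $g=0$ and we may switch $f$ on at a positive time, it suffices to assume $\norm{u_0}_{L^\infty}\leq R$. Indeed, by local existence and smoothing, all these solutions lie in a fixed ball of $C^{d+2}$ at a common time $t_0(R,\nu)>0$.
\end{remark}

\begin{remark}
Theorem~\ref{t:main} does not settle the unforced problem. The force depends on $R$, and although it is small in a scale invariant norm, it is very large in $L^\infty$. We make no attempt to estimate $M$ or $\lambda$.
\end{remark}

\section{The eddy viscosity formulation}\label{s:eddy}
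Homogenization does not preserve the form of \eqref{e:ns1}, so we work in a larger class. A \emph{system} is a pair $S=(A,B)$ of Fourier multipliers
\[
A(\xi)=P(\xi)\mathcal{A}(\xi)P(\xi),\qquad B(\xi)=iP(\xi)\mathcal{Q}(\xi),\qquad A(0)=0,\quad B(0)=0.
\]
Here $\mathcal{A}(\xi)$ is a matrix whose entries are real quadratic forms in $\xi$, and $\mathcal{Q}(\xi)$ is a linear map from symmetric matrices to vectors whose entries are real linear forms in $\xi$. The corresponding equation is
\begin{equation}\label{e:system}
\del_tu+Au+B(u\otimes u)=F.
\end{equation}
Systems form a finite dimensional real vector space. Let $\mu(S)$ be the largest number such that $\operatorname{Re}\,(\bar v\cdot A(\xi)v)\geq\mu|\xi|^2|v|^2$ for $v\perp\xi$, and let $b(S)=\sup_{|\xi|=1}|B(\xi)|$. We call $S$ \emph{elliptic} if $\mu(S)>0$. We denote by $S_{\nu,a}$ the system
\[
A(\xi)=\nu|\xi|^2P(\xi),\qquad B(\xi)\Pi=iaP(\xi)\Pi\xi.
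\]
Thus $S_{\nu,1}$ is \eqref{e:ns1}--\eqref{e:ns2}, $\mu(S_{\nu,a})=\nu$, and $b(S_{\nu,a})\leq|a|$.

Solutions of \eqref{e:system} on $[0,T]$ are always assumed to satisfy $\norm{u}_2<\infty$, and may be complex valued. By dominated convergence this norm depends continuously on $T$. If $S$ is elliptic and $\del_tu+Au=H$, then Duhamel's formula gives
\begin{equation}\label{e:duhamel}
|\hat u(\xi,t)|\leq e^{-\mu|\xi|^2t}|\hat u_0(\xi)|+\frac{\sup|\hat H(\xi,\cdot)|}{\mu|\xi|^2}.
\end{equation}
In particular, solutions of \eqref{e:system} satisfy
\begin{equation}\label{e:basic}
\norm{u}_2\leq\norm{u_0}_2+\frac4\mu\bigl(\norm{F}_0+b\norm{u\otimes u}_1\bigr).
\end{equation}

\begin{definition}
Let $f$ be a real, time independent trigonometric polynomial. We say that $f$ \emph{$(R,\theta)$-stabilizes} $S$ if there is an $M$ with the following property. For every $T$, every solution of \eqref{e:system} on $[0,T]$ with $F=f+g$ and $\norm{u_0}_2+\norm{g}_0\leq R$ satisfies
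\[
\norm{u}_2\leq M,\qquad\norm{u(t)}_{-2}\leq\theta\quad\text{for }\theta\leq t\leq T.
\]
\end{definition}

The arbitrary force $g$ is what makes an induction possible, because all homogenization errors will be put into it.

\subsection*{The stirring flow}
Let $\kappa$ run over the $d$ coordinate vectors, with weight $p_\kappa=2$, and the $2^{d-1}$ vectors $(1,\pm1,\dots,\pm1)$, with weight $p_\kappa=d^22^{1-d}$. With $n=\kappa/|\kappa|$,
\[
\sum_\kappa p_\kappa n_in_jn_ln_r=\delta_{ij}\delta_{lr}+\delta_{il}\delta_{jr}+\delta_{ir}\delta_{jl},\qquad\sum_\kappa p_\kappa n_in_j=(d+2)\delta_{ij}.
\]
For each $\kappa$, attach to the wave vectors $k=\kappa,2\kappa,\dots,(d-1)\kappa$ mutually orthogonal real vectors $e\perp\kappa$ with $|e|^2=p_\kappa|k|^2$. These wave vectors are all distinct up to sign. Define
\[
W(y)=\eps\sum_{(k,e)}e\sin(k\cdot y),
\]
where $\eps>0$ is small. For each $\kappa$ the matrices $|k|^{-2}e\otimes e$ add up to $p_\kappa P(\kappa)$, so
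\begin{equation}\label{e:isotropy}
\sum_{(k,e)}|k|^{-2}n_in_je_le_r=(d+1)\delta_{ij}\delta_{lr}-\delta_{il}\delta_{jr}-\delta_{ir}\delta_{jl}.
\end{equation}

\subsection*{The effective system}
Fix a compact set $\K$ of elliptic systems, and let $S\in\K$. Unless stated otherwise, constants $C$ and the smallness of $\eps$ depend only on $\K$ and $d$.

For a sequence $h=(h_k)$ indexed by $k\in\Z^d\setminus\{0\}$, put
\[
(W\star h)_k=\sum_{l\neq0}\hat W(k-l)\otimes h_l,\qquad k\in\Z^d.
\]
Let $\eta\in[-\frac12,\frac12]^d$, so that $|k|/2\leq|k+\eta|\leq C|k|$ for $k\neq0$. Given a sequence $\Pi$ of symmetric matrices, the \emph{cell problem} is to find $h_k\perp k+\eta$ with
\begin{equation}\label{e:cell}
A(k+\eta)h_k+2B(k+\eta)(W\star h)_k=B(k+\eta)\Pi_k,\qquad k\neq0.
\end{equation}
Let $D_\eta$ be multiplication by $A(k+\eta)^{-1}B(k+\eta)$, the inverse being taken on $(k+\eta)^\perp$. This operator and its derivatives in $(\eta,S)$ are bounded on $\ell^1$. Hence for small $\eps$ the solution of \eqref{e:cell} is $h=G_\eta\Pi$, where
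\begin{equation}\label{e:neumann}
G_\eta=\sum_{j\geq0}(-2D_\eta\,W\star{})^jD_\eta
\end{equation}
is bounded on $\ell^1$ and smooth in $(\eta,S,\eps)$.

For $U\in\C^d$ define the corrector and its mean stress by
\[
\chi^\eta U=-2G_\eta(\hat W\otimes U),\qquad m(\eta)U=(W\star\chi^\eta U)_0.
\]
Since $B$ and $\hat W$ are odd and $A$ is even, the sequence $\chi^0U$ is even in $k$. Therefore
\begin{equation}\label{e:parity}
m(0)=0.
\end{equation}
Write $\chi_k=\chi^0_k$ for $k\neq0$, and let $\chi_0$ be the identity. Define linear maps on symmetric matrices by
\[
X_k(U\otimes U')=\sum_{l\in\Z^d}\chi_lU\otimes\chi_{k-l}U',\qquad\mathcal{T}\Pi=X_0\Pi-2(W\star G_0X\Pi)_0,
\]
where $X\Pi=(X_k\Pi)_{k\neq0}$. The \emph{effective system} $S'=\Phi_\eps(S)$ is
\begin{equation}\label{e:effective}
A'(\xi)=A(\xi)+2B(\xi)\,[\xi\cdot\nabla m(0)]\,P(\xi),\qquad B'(\xi)=B(\xi)\mathcal{T}.
\end{equation}
As $A$ is real while $B$ and $\hat W$ are imaginary, $m$ is imaginary and $\mathcal{T}$ is real. So $S'$ is again a system.

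The next proposition says that stirring $S$ on a fine enough scale turns it into $S'$. We prove it in Section~\ref{s:gexist}.

\begin{proposition}\label{p:step}
There is an $\eps_0=\eps_0(\K,d)>0$ such that the following holds for all $S\in\K$, $0<\eps\leq\eps_0$ and $R,\theta,\sigma>0$. Suppose that $f'$ $(R+\sigma,\theta)$-stabilizes $\Phi_\eps(S)$. Then for every sufficiently large integer $K$, the force
\[
f(x)=f'(x)+K^3F_S(Kx),\qquad\text{where }F_S=AW+B(W\otimes W),
\]
$(R,\theta+\sigma)$-stabilizes $S$.
\end{proposition}

\section{Decay of the Reynolds number}\label{s:decay}
In this section we compute $\Phi_\eps$ to leading order, and then iterate it.

\begin{lemma}\label{l:beta}
There is a smooth vector field $\beta$ on the set of elliptic systems such that $\Phi_\eps(S)=S+\eps^2\beta(S)+O(\eps^3)$, uniformly on compact sets. Moreover
\[
\beta(S_{\nu,a})=S_{\gamma a^2/\nu,\;a^3/\nu^2},\qquad\text{where }\gamma=\frac{d^2-d+2}{2}\geq2.
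\]
\end{lemma}
\begin{proof}
By \eqref{e:neumann}, $\Phi_\eps(S)$ is smooth in $(S,\eps)$. For $k\neq0$ both $\chi^\eta_k$ and $X_k$ are $O(\eps)$, so $m$ and $\mathcal{T}-\mathrm{Id}$ are $O(\eps^2)$. This proves the first claim. To find the coefficient of $\eps^2$ we may replace $G_\eta$ by $D_\eta$, and then different modes of $W$ do not interact. So let $S=S_{\nu,a}$, and consider one mode $e\sin(k\cdot y)$. Its Fourier coefficients at $\pm k$ are $\pm e/(2i)$. Put $n=k/|k|$.

We begin with the viscosity. For $U\perp\eta$, the coefficient of $\eps$ in $\chi^\eta_{\pm k}U$ is
\begin{equation}\label{e:hpm}
h_\pm=-\frac{a}{2\nu}\,\frac{P(k\pm\eta)}{|k\pm\eta|^2}\bigl[(U\cdot k)e\pm(e\cdot\eta)U\bigr].
\end{equation}
The derivative of $\zeta\mapsto P(\zeta)e/|\zeta|^2$ at $k$ in the direction $\eta$ is $-|k|^{-4}\bigl(2(k\cdot\eta)e+(e\cdot\eta)k\bigr)$. Hence
\[
h_--h_+=\frac{a}{\nu|k|^2}\bigl[(e\cdot\eta)U-2(U\cdot n)(e\cdot\eta)n-2(U\cdot n)(n\cdot\eta)e\bigr]+O(|\eta|^2).
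\]
The mode contributes $\frac1{2i}e\otimes(h_--h_+)$ to $m(\eta)U$. So for $U\perp\xi$ its contribution to $(A'-A)(\xi)U$ is
\begin{equation}\label{e:onemode}
\frac{a^2}{2\nu|k|^2}P(\xi)\bigl[(e\cdot\xi)^2U-2(U\cdot n)(e\cdot\xi)^2n-6(U\cdot n)(n\cdot\xi)(e\cdot\xi)e\bigr].
\end{equation}
Summing over the modes with \eqref{e:isotropy} gives
\[
\frac{a^2}{2\nu}\bigl[(d-1)(d+2)-2(d+1)+6\bigr]|\xi|^2U=\frac{\gamma a^2}{\nu}|\xi|^2U.
\]

We turn to the nonlinearity. At $\eta=0$, formula \eqref{e:hpm} reads $h_\pm=\alpha e$ with $\alpha=-a(U\cdot k)/(2\nu|k|^2)$. So the mode contributes $2\alpha^2e\otimes e$ to $X_0(U\otimes U)$. To leading order $X_{\pm k}(U\otimes U)=2\alpha\,U\otimes e$, and $D_0$ maps this to $\mp2i\alpha^2e$. The contribution to $(W\star G_0X(U\otimes U))_0$ is therefore also $2\alpha^2e\otimes e$. By \eqref{e:isotropy}, the coefficient of $\eps^2$ in $\mathcal{T}(U\otimes U)$ is
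\[
-\frac{a^2}{2\nu^2}\sum_{(k,e)}\frac{(U\cdot n)^2}{|k|^2}\,e\otimes e=\frac{a^2}{\nu^2}\Bigl(U\otimes U-\frac{d+1}{2}(U\cdot U)\,\mathbb{I}\Bigr).
\]
Since $B(\xi)$ annihilates the identity matrix $\mathbb{I}$, the proof is complete.
\end{proof}

\begin{remark}
One mode would not do. For $\xi\parallel e$ and $U\parallel n$, the expression \eqref{e:onemode} is a negative multiple of $U$. This is the classical long wave instability of the Kolmogorov flow.
\end{remark}

\begin{lemma}\label{l:iterate}
For every $c_0>0$ there exist $s>0$ and a compact set $\K$ of elliptic systems with the following property. For all large integers $J$, with $\eps=(s/J)^{1/2}$, the systems
\[
S_0=S_{1,1},\qquad S_{j+1}=\Phi_\eps(S_j)
\]
lie in $\K$ for $0\leq j\leq J$, and $1+b(S_J)\leq c_0\,\mu(S_J)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:beta}, the integral curve of $\beta$ through $S_{1,1}$ is $S_{\nu(s),a(s)}$, where $\dot\nu=\gamma a^2/\nu$ and $\dot a=a^3/\nu^2$. Explicitly,
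\[
\nu(s)^{2-2/\gamma}=1+(2\gamma-2)s,\qquad a(s)=\nu(s)^{1/\gamma}.
\]
Since $\gamma>1$ we can fix $s$ with $1+a(s)\leq c_0\nu(s)/2$. Let $\K$ be a compact neighbourhood of the curve up to this time, consisting of elliptic systems. The sequence $S_j$ is Euler's scheme for $\beta$, with step $\eps^2$ and an error $O(\eps^3)$ per step. By the discrete Gronwall inequality it stays within $O(\eps)$ of the curve for $j\leq J$. As $\mu$ and $b$ are continuous, the lemma follows.
\end{proof}

\section{Global existence}\label{s:gexist}
We start with the case of small Reynolds number. It plays the role of the theorem of \cite{iyer} for our class of systems.

\begin{lemma}\label{l:small}
Given $R,\theta>0$ there is a $c_0>0$ such that the zero force $(R,\theta)$-stabilizes every system with $1+b\leq c_0\mu$.
\end{lemma}
\begin{proof}
For small $c_0$ we have $\mu\geq4$ and $16bR<\mu$. Then \eqref{e:basic} gives $\norm{u}_2\leq R+4b\mu^{-1}\norm{u}_2^2$, and continuity in $T$ shows that $\norm{u}_2\leq2R$. Now \eqref{e:duhamel} gives
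\[
\norm{u(t)}_{-2}\leq e^{-\mu t}R+(R+4bR^2)/\mu.
\]
This is at most $\theta$ for $t\geq\theta$ if $c_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:step}]
We use the lemmas and the notation of Appendix~\ref{s:cell}. We will choose a frequency cutoff $\Lambda\geq1$, and then $K>3\Lambda$. We assume from the start that $\hat f'$ is supported in $\{|\xi|\leq\Lambda\}$. Let $u$ solve \eqref{e:system} on $[0,T]$, with $F=f+g$ and $\norm{u_0}_2+\norm{g}_0\leq R$.

\smallskip\noindent\emph{Step 1. Splitting the equation.}
Let $V$ be the flow of Lemma~\ref{l:V}. Put $\tau=K^2t$ and $V_K(x,t)=KV(Kx,\tau)$. Then $V_K$ solves \eqref{e:system} with force $K^3F_S(Kx)$ and zero initial data. Hence $w=u-V_K$ satisfies
\[
\del_tw+Aw+2B(V_K\otimes w)+B(w\otimes w)=f'+g,\qquad w(0)=u_0.
\]
Every frequency is uniquely of the form $\xi+Kk$, with $\xi\in\Z^d\cap[-K/2,K/2)^d$ and $k\in\Z^d$. From now on $\xi$ lies in this cube. For any field $\phi$ define
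\[
\phi^\sharp(\xi)=\sum_k\sup_t|\hat\phi(\xi+Kk,t)|,\qquad[\phi]_s=\sum_\xi\jap{\xi}^s\phi^\sharp(\xi).
\]
Since $|\xi|$ is the distance from $\xi+Kk$ to $K\Z^d$, for $s\geq0$ we have
\[
[\phi]_s\leq\norm{\phi}_s,\qquad[\phi\otimes\psi]_s\leq[\phi]_s[\psi]_s.
\]

Let $\Pi=w\otimes w$. For fixed $\xi$ write $\eta=\xi/K$ and
\[
U=\hat w(\xi),\qquad h_k=\hat w(\xi+Kk)\ \ (k\neq0),\qquad\Pi_k=\hat\Pi(\xi+Kk).
\]
The equation for $w$ becomes
\begin{equation}\label{e:low}
\del_tU+A(\xi)U+B(\xi)\bigl(2K(V\star h)_0+\Pi_0\bigr)=\hat f'(\xi)+\hat g(\xi),
\end{equation}
together with the system \eqref{e:high} for $h$, with source
\[
H_k=-B(k+\eta)\bigl(2\hat V(k)\otimes U+K^{-1}\Pi_k\bigr)+K^{-2}\hat g(\xi+Kk).
\]
Accordingly $h=h^1+K^{-1}h^2+h^3$, where
\[
h^1=-2\G_\eta(\hat V\otimes U),\qquad h^2=-\G_\eta\Pi,
\]
and $h^3$ is produced by $g$ and the initial data.

\smallskip\noindent\emph{Step 2. Bounds that are uniform in $K$.}
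Let
\[
r(\xi)=g^\sharp(\xi)+\sum_k\jap{\xi+Kk}^2|\hat u_0(\xi+Kk)|,
\]
so that $\sum_\xi r(\xi)\leq R$. Lemma~\ref{l:high} gives
\begin{equation}\label{e:hbounds}
\norm{h^1}_*\leq C\eps\sup|U|,\qquad\norm{h^2}_*\leq C\Pi^\sharp(\xi),\qquad\norm{h^3}_*\leq CK^{-2}r(\xi).
\end{equation}
We use Lemma~\ref{l:parity} for $h^1$, and \eqref{e:hbounds} for $h^2$ and $h^3$, to obtain
\begin{equation}\label{e:stress}
\bigl|B(\xi)\bigl(2K(V\star h)_0+\Pi_0\bigr)\bigr|\leq C\bigl(\eps^2|\xi|^2\sup|U|+|\xi|\Pi^\sharp(\xi)+r(\xi)\bigr).
\end{equation}
Now apply \eqref{e:duhamel} to \eqref{e:low}. For small $\eps$ the first term on the right of \eqref{e:stress} is absorbed, and we find
\[
\jap{\xi}^2\sup|U|\leq C\bigl(r(\xi)+\jap{\xi}\Pi^\sharp(\xi)\bigr)\qquad\text{for }|\xi|>\Lambda.
\]
For every $\xi$, \eqref{e:hbounds} gives
\[
w^\sharp(\xi)\leq C\bigl(\sup|U|+K^{-1}\Pi^\sharp(\xi)+K^{-2}r(\xi)\bigr).
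\]
Let $v$ be the projection of $w$ onto frequencies of length at most $\Lambda$. Summing the last two inequalities, and using $\jap{\xi}\leq CK$, we get
\begin{equation}\label{e:boot}
[w]_2\leq C_1\bigl(\norm{v}_2+R+\Lambda^{-1}[w]_2^2\bigr),
\end{equation}
where $C_1\geq1$ depends only on $\K$ and $d$.

Let $M'\geq R+\sigma$ be a bound given by the hypothesis on $S'=\Phi_\eps(S)$, and set $N=C_1(2M'+R+2)$. In Steps 3 and 4 we assume that
\begin{equation}\label{e:assume}
[w]_2\leq N\quad\text{on }[0,T],
\end{equation}
and improve this to a strict inequality. Constants $C_\Lambda$ may depend on $\Lambda$, $N$, $R$ and $f'$, but not on $K$, $T$, $u_0$ or $g$. By \eqref{e:low} and \eqref{e:stress},
\begin{equation}\label{e:lip}
\norm{\del_tv}_2\leq C_\Lambda.
\end{equation}

\smallskip\noindent\emph{Step 3. The low modes solve the effective system.}
Let $g_\Lambda$ be the projection of $g$ onto frequencies of length at most $\Lambda$, and define $g'$ by
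\begin{equation}\label{e:veq}
\del_tv+A'v+B'(v\otimes v)=f'+g_\Lambda+g'.
\end{equation}
We claim that for large $K$,
\begin{equation}\label{e:error}
\norm{g'}_0\leq CN^2/\Lambda+C_\Lambda/K\qquad\text{on }[1/K,T].
\end{equation}
At frequencies longer than $\Lambda$ we have $g'=B'(v\otimes v)$, and these contribute at most $C\Lambda^{-1}\norm{v}_2^2\leq CN^2/\Lambda$. For $|\xi|\leq\Lambda$, subtracting \eqref{e:low} from \eqref{e:veq} gives $\hat g'(\xi)=E_1+E_2+E_3$, where
\begin{align*}
E_1&=(A'-A)(\xi)U-2KB(\xi)(V\star h^1)_0,\\
E_2&=B(\xi)\bigl(\mathcal{T}\,\widehat{v\otimes v}(\xi)-\Pi_0-2(V\star h^2)_0\bigr),\\
E_3&=-2KB(\xi)(V\star h^3)_0.
\end{align*}
By \eqref{e:hbounds}, $|E_3|\leq C_\Lambda/K$.

Let $\rho(\tau)=K^{-2}+e^{-c\tau}$. For $t\geq1/K$ we have $\tau\geq K$, so $\rho\leq2K^{-2}$ once $K$ is large. Write $\hat V\otimes U=\hat W\otimes U+(\hat V-\hat W)\otimes U$. Lemmas~\ref{l:V} and~\ref{l:static}, with \eqref{e:lip}, give
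\begin{equation}\label{e:h1}
\norm{(h^1-\chi^\eta U)/\rho}_*\leq C_\Lambda\qquad\text{on }[0,T].
\end{equation}
Hence $(V\star h^1)_0=m(\eta)U+O(C_\Lambda K^{-2})$ for $t\geq1/K$. By \eqref{e:parity},
\[
Km(\xi/K)=\xi\cdot\nabla m(0)+O(C_\Lambda/K).
\]
Comparing with \eqref{e:effective}, we obtain $|E_1|\leq C_\Lambda/K$ for $t\geq1/K$.

To estimate $E_2$ we split $w=w^a+w^b+w^c$ on $[0,T]$. For $|\xi|\leq\Lambda$ let
\[
\hat w^a(\xi+Kk)=\chi_kU\ \ (k\in\Z^d),\qquad\hat w^c(\xi+Kk)=(h^1-\chi^\eta U)_k\ \ (k\neq0),
\]
and let all other coefficients of $w^a$ and $w^c$ vanish. Then $w^b$ consists of the modes of $w$ with $|\xi|>\Lambda$, and of $(\chi^\eta-\chi^0)U+K^{-1}h^2+h^3$ for $|\xi|\leq\Lambda$. By \eqref{e:hbounds}, \eqref{e:assume} and \eqref{e:h1},
\[
[w^a]_1\leq CN,\qquad[w^b]_1\leq N/\Lambda+C_\Lambda/K,\qquad[w^c/\rho]_0\leq C_\Lambda.
\]
We have $\Pi=\Pi^a+\Pi^b+\Pi^c$, where
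\[
\Pi^a=w^a\otimes w^a,\qquad\Pi^b=w^b\otimes(2w^a+w^b),\qquad\Pi^c=w^c\otimes(w+w^a+w^b).
\]
The bounds above and \eqref{e:lip} give
\begin{gather*}
[\Pi^a]_0+[\del_t\Pi^a]_0+[\Pi^c/\rho]_0\leq C_\Lambda,\\
[\Pi^b]_1\leq CN^2/\Lambda+C_\Lambda/K.
\end{gather*}
Since $K>3\Lambda$, for $|\xi|\leq\Lambda$ we have the exact formula
\[
\Pi^a_k=X_k\,\widehat{v\otimes v}(\xi).
\]
Apply Lemma~\ref{l:static} to $\Pi^a+\Pi^c$ and Lemma~\ref{l:high} to $\Pi^b$, and use $G_\eta=G_0+O(\Lambda/K)$. For $t\geq1/K$ this yields
\[
\Pi_0+2(V\star h^2)_0=\Pi^a_0-2(W\star G_0\Pi^a)_0+O\bigl((\Pi^b)^\sharp(\xi)+C_\Lambda/K\bigr).
\]
The first two terms on the right add up to $\mathcal{T}\,\widehat{v\otimes v}(\xi)$. Therefore
\[
\sum_{|\xi|\leq\Lambda}\sup_{t\geq1/K}|E_2|\leq C[\Pi^b]_1+C_\Lambda/K,
\]
and \eqref{e:error} follows.

\smallskip\noindent\emph{Step 4. Conclusion.}
Fix $\Lambda\geq N^2$ so large that $CN^2/\Lambda\leq\sigma/4$ in \eqref{e:error} and $N/\Lambda^2\leq\sigma/2$. Then take $K$ large. By \eqref{e:lip},
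\[
\norm{v}_2\leq\norm{u_0}_2+\sigma/2\qquad\text{on }[0,\min(T,1/K)].
\]
If $T>1/K$, then by \eqref{e:error} we also have $\norm{g_\Lambda+g'}_0\leq\norm{g}_0+\sigma/2$ on $[1/K,T]$. So the hypothesis on $S'$ applies to \eqref{e:veq}, started at time $1/K$, and gives $\norm{v}_2\leq M'$ on $[1/K,T]$. In either case $\norm{v}_2\leq2M'$ on $[0,T]$, and \eqref{e:boot} yields
\[
[w]_2\leq C_1(2M'+R+1)<N.
\]
The quantity $[w]_2$ is continuous in $T$, and is at most $R$ when $T=0$. Our choice of $\Lambda$ and $K$ did not depend on $T$. Hence \eqref{e:assume} always holds.

It follows that $\norm{u}_0\leq N+CK$. Since
\[
\norm{u\otimes u}_1\leq2\norm{u}_0\norm{u}_1\leq2\norm{u}_0^{3/2}\norm{u}_2^{1/2},
\]
inequality \eqref{e:basic} bounds $\norm{u}_2$ independently of $T$, $u_0$ and $g$. Finally, $w-v$ only has frequencies longer than $\Lambda$. So for $t\geq\theta+1/K$,
\[
\norm{u(t)}_{-2}\leq\norm{v(t)}_{-2}+N/\Lambda^2+C/K\leq\theta+\sigma.
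\]
As we may assume $1/K\leq\sigma$, the proof is complete.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Replacing $u(x,t)$ by $\nu^{-1}u(x,t/\nu)$, and adjusting $R$ and $\delta$, we may assume $\nu=1$ and $\delta\leq1$. We may also assume $q<\infty$. By \eqref{e:embed} there is an $R_1$ such that all the data in the theorem satisfy $\norm{u_0}_2+\norm{g}_0<R_1$.

\smallskip\noindent\emph{The force.}
Take $c_0$ from Lemma~\ref{l:small} for the pair $(R_1+2,\delta/2)$. Take $s$, $\K$ and $S_0,\dots,S_J$ from Lemma~\ref{l:iterate}, with $J$ so large that $\eps\leq\eps_0(\K,d)$. The zero force $(R_1+2,\delta/2)$-stabilizes $S_J$. Apply Proposition~\ref{p:step} to $S_{J-1},\dots,S_0$ in turn, with $\sigma=\delta/(2J)$. We obtain integers $K_{J-1}\ll\dots\ll K_0$ such that
\[
f(x)=\sum_{j=0}^{J-1}K_j^3F_{S_j}(K_jx)
\]
$(R_1+1,\delta)$-stabilizes the Navier-Stokes system $S_0$. Let $M$ be the corresponding bound.

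The $j$th term of $f$ has its frequencies in $\{K_j\leq|\xi|\leq CK_j\}$, and $\norm{F_{S_j}}_0\leq C\eps$. Choosing the $K_j$ so that these annuli are well separated, we get
\[
\norm{f}_{B^{-3}_{\infty,q}}^q\leq CJ\eps^q=Cs\,\eps^{q-2}.
\]
Here $C$ and $s$ do not depend on $J$, so the norm is at most $\delta$ when $J$ is large.

\smallskip\noindent\emph{Global existence.}
By Theorem~\ref{t:local} and the a priori bound, every complex pair $(u_0,g)$ with $\norm{u_0}_2+\norm{g}_0\leq R_1+1$ has a global solution, with $\norm{u}_2\leq M$. For real smooth data the solution is real, and it is smooth by standard parabolic regularity. Up to a change of constants, this proves (1).

\smallskip\noindent\emph{Convergence.}
On each interval $[0,T]$ the solution is a holomorphic function of $(u_0,g)$ in the ball of radius $R_1+1$, and is bounded by $M$. By Cauchy's estimate its derivative has norm at most $M$ on the ball of radius $R_1$. That is, if $u$ comes from the smaller ball, then solutions of
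\[
\del_tz+Az+2B(u\otimes z)=\phi
\]
satisfy $\norm{z}_2\leq M(\norm{z(0)}_2+\norm{\phi}_0)$.

Suppose $\phi=0$, and let $\lambda=1/(2M)$. Then $e^{\lambda t}z$ solves the same equation with right side $\lambda e^{\lambda t}z$. Hence $\norm{e^{\lambda t}z}_2\leq2M\norm{z(0)}_2$. Integrating along the segment between two initial data gives
\begin{equation}\label{e:sync}
\norm{u(t)-\tilde u(t)}_2\leq2Me^{-\lambda t}\norm{u_0-\tilde u_0}_2,
\end{equation}
which implies the inequality in (2).

Finally let $g$ be independent of time, and let $u$ start from rest. For some $t_0>0$ and all $t'\in[0,t_0]$, the pair $(u(t'),g)$ lies in the ball of radius $R_1$. So \eqref{e:sync} gives
\[
\norm{u(t+t')-u(t)}_2\leq2MR_1e^{-\lambda t}.
\]
Thus $u(t)$ converges, and its limit is a steady state. By \eqref{e:sync} all the other solutions have the same limit.
\end{proof}

\appendix
\section{Bounds for the cell problem}\label{s:cell}
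Here we prove the estimates on the fine scale that were used above. Throughout, $S\in\K$, $\eps$ is small, and $\eta\in[-\frac12,\frac12]^d$. We extend $A(\zeta)$ to an invertible matrix by adding $|\zeta|^2(\mathbb{I}-P(\zeta))$, which has no effect on divergence free fields. Let $c=\frac18\min(1,\min_{\K}\mu)$. Then
\begin{equation}\label{e:semigroup}
|e^{-\tau A(k+\eta)}|\leq e^{-2c|k|^2\tau}\qquad\text{for }k\neq0.
\end{equation}

\begin{lemma}\label{l:V}
The problem
\[
\del_\tau V+AV+B(V\otimes V)=F_S,\qquad V(0)=0,
\]
has a global solution. It is odd in $y$, and $\norm{e^{c\tau}(V-W)}_2\leq C\eps$ on $[0,\infty)$.
\end{lemma}
\begin{proof}
The difference $Z=V-W$ must satisfy $\del_\tau Z+AZ=-B(Z\otimes(Z+2W))$, with $Z(0)=-W$. By \eqref{e:semigroup} with $\eta=0$, Duhamel's formula defines a contraction on the ball $\norm{e^{c\tau}Z}_2\leq2\norm{W}_2$ when $\eps$ is small. It preserves odd fields.
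\end{proof}

For a sequence of functions of $\tau$ on an interval starting at $0$, write
\[
\norm{h}_*=\sum_{k\neq0}\sup_\tau|h_k(\tau)|.
\]
The series \eqref{e:neumann} and its derivatives in $\eta$ converge in this norm too, so the bounds on $G_\eta$ remain valid for it. Define $V\star h$ in the same way as $W\star h$, and consider
\begin{equation}\label{e:high}
\del_\tau h_k+A(k+\eta)h_k+2B(k+\eta)(V\star h)_k=H_k,\qquad k\neq0.
\end{equation}

\begin{lemma}\label{l:high}
Let $\rho>0$ be bounded, with $e^{c\tau}\rho(\tau)$ nondecreasing. Given $h(0)$ and $H$ for which the right side below is finite, \eqref{e:high} has a unique solution with $\norm{h}_*<\infty$, and
\[
\norm{h/\rho}_*\leq C\sum_{k\neq0}\Bigl(\frac{|h_k(0)|}{\rho(0)}+|k|^{-2}\sup_\tau\frac{|H_k|}{\rho}\Bigr).
\]
\end{lemma}
\begin{proof}
We have $e^{-2c|k|^2\tau}\leq\rho(\tau)/\rho(0)$, and
\[
\int_0^\tau e^{-2c|k|^2(\tau-\tau')}\rho(\tau')\,d\tau'\leq\frac{\rho(\tau)}{c|k|^2}.
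\]
With \eqref{e:semigroup}, this proves the estimate when $V=0$. Since $|B(k+\eta)|\leq C|k|$ and $\norm{V}_0\leq C\eps$, the term containing $V$ adds at most $C\eps\norm{h/\rho}_*$ to the right side. A contraction argument gives existence and the bound. The case $\rho=1$ gives uniqueness.
\end{proof}

We write $\G_\eta\Pi$ for the solution of \eqref{e:high} with $h(0)=0$ and $H_k=B(k+\eta)\Pi_k$. Thus $\norm{\G_\eta\Pi}_*\leq C\norm{\Pi}_*$. The next lemma is the reason for stirring with an odd flow. It cancels the factor $K$ in \eqref{e:low}.

\begin{lemma}\label{l:parity}
Let $U(\tau)\in\C^d$ be bounded and continuous, and let $h^\eta=\G_\eta(\hat V\otimes U)$. Then
\[
\sup|(V\star h^\eta)_0|\leq C\eps^2|\eta|\sup|U|.
\]
\end{lemma}
\begin{proof}
When $\eta=0$, the problem is invariant under $h_k\mapsto h_{-k}$, because $B$ and $\hat V$ are odd and $A$ is even. So $h^0$ is even in $k$, and $(V\star h^0)_0=0$. The difference $h^\eta-h^0$ solves \eqref{e:high} with zero initial data and
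\[
H_k=\bigl(A(k)-A(k+\eta)\bigr)h^0_k+\bigl(B(k+\eta)-B(k)\bigr)\bigl(\hat V(k)\otimes U-2(V\star h^0)_k\bigr).
\]
By homogeneity, the differences of $A$ and of $B$ are at most $C|k||\eta|$ and $C|\eta|$ respectively. Also $\norm{h^0}_*\leq C\eps\sup|U|$. Lemma~\ref{l:high} now gives $\norm{h^\eta-h^0}_*\leq C\eps|\eta|\sup|U|$, and the claim follows from $\norm{V}_0\leq C\eps$.
\end{proof}

\begin{lemma}\label{l:static}
Let $K\geq1$ and $\rho(\tau)=K^{-2}+e^{-c\tau}$. Then
\[
\bigl\lVert\bigl(\G_\eta(\Pi+\Pi')-G_\eta\Pi\bigr)/\rho\bigr\rVert_*\leq C\bigl(\norm{\Pi}_*+K^2\norm{\del_\tau\Pi}_*+\norm{\Pi'/\rho}_*\bigr).
\]
\end{lemma}
\begin{proof}
The difference $\G_\eta(\Pi+\Pi')-G_\eta\Pi$ solves \eqref{e:high} with initial data $-G_\eta\Pi(0)$ and
\[
H_k=B(k+\eta)\bigl(\Pi'_k-2((V-W)\star G_\eta\Pi)_k\bigr)-(G_\eta\del_\tau\Pi)_k.
\]
We have $\rho(0)\geq1$, $\rho\geq K^{-2}$ and $\norm{(V-W)/\rho}_0\leq C\eps$. Apply Lemma~\ref{l:high}.
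\end{proof}

We end with the local theory, which is standard in these norms.

\begin{theorem}\label{t:local}
Let $S$ be elliptic and $L>0$. There is a $T=T(S,L)>0$ such that, whenever $\norm{u_0}_2+\norm{F}_0<L$, equation \eqref{e:system} has a unique solution on $[0,T]$. The solution depends holomorphically on $(u_0,F)$, and its derivative is the unique solution of the linearized equation.
\end{theorem}
\begin{proof}
By \eqref{e:duhamel}, the linear part of Duhamel's formula has norm at most $C(S)L$. Since
\[
\int_0^Te^{-\mu|\xi|^2t}|\xi|\,dt\leq(T/\mu)^{1/2},
\]
the bilinear part has norm at most $b(T/\mu)^{1/2}$ with respect to $\norm{\cdot}_2$. For small $T$ the Picard iterates therefore converge uniformly in the data, and each of them is a polynomial in $(u_0,F)$. The same bound gives uniqueness for the equation and for its linearization.
\end{proof}

\begin{thebibliography}{99}
\bibitem{agresti} A. Agresti, \emph{On the absence of blow-up in the 3D Navier-Stokes equations with transport noise}, arXiv:2607.15140.
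\bibitem{av} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, Ann. PDE \textbf{11} (2025).
\bibitem{bmn} A. Babin, A. Mahalov and B. Nicolaenko, \emph{Global regularity of 3D rotating Navier-Stokes equations for resonant domains}, Indiana Univ. Math. J. \textbf{48} (1999).
\bibitem{bo} G. Ben Arous and H. Owhadi, \emph{Super-diffusivity in a shear flow model from perpetual homogenization}, Comm. Math. Phys. \textbf{227} (2002).
\bibitem{cg} J.-Y. Chemin and I. Gallagher, \emph{On the global wellposedness of the 3-D Navier-Stokes equations with large initial data}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006).
\bibitem{ckrz} P. Constantin, A. Kiselev, L. Ryzhik and A. Zlato\v{s}, \emph{Diffusion and mixing in fluid flow}, Ann. of Math. \textbf{168} (2008).
\bibitem{df} B. Dubrulle and U. Frisch, \emph{Eddy viscosity of parity-invariant flow}, Phys. Rev. A \textbf{43} (1991).
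\bibitem{fhln} F. Flandoli, M. Hofmanov\'a, D. Luo and T. Nilssen, \emph{Global well-posedness of the 3D Navier-Stokes equations perturbed by a deterministic vector field}, Ann. Appl. Probab. \textbf{32} (2022).
\bibitem{fl} F. Flandoli and D. Luo, \emph{High mode transport noise improves vorticity blow-up control in 3D Navier-Stokes equations}, Probab. Theory Related Fields \textbf{180} (2021).
\bibitem{fns} D. Forster, D. R. Nelson and M. J. Stephen, \emph{Large-distance and long-time properties of a randomly stirred fluid}, Phys. Rev. A \textbf{16} (1977).
\bibitem{fss} U. Frisch, Z.-S. She and P.-L. Sulem, \emph{Large-scale flow driven by the anisotropic kinetic alpha effect}, Physica D \textbf{28} (1987).
\bibitem{gvf} S. Gama, M. Vergassola and U. Frisch, \emph{Negative eddy viscosity in isotropically forced two-dimensional flow: linear and nonlinear dynamics}, J. Fluid Mech. \textbf{260} (1994).
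\bibitem{iyer} G. Iyer, \emph{A stochastic Lagrangian proof of global existence of the Navier-Stokes equations for flows with small Reynolds number}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009).
\bibitem{ixz} G. Iyer, X. Xu and A. Zlato\v{s}, \emph{Convection-induced singularity suppression in the Keller-Segel and other non-linear PDEs}, Trans. Amer. Math. Soc. \textbf{374} (2021).
\bibitem{kx} A. Kiselev and X. Xu, \emph{Suppression of chemotactic explosion by mixing}, Arch. Ration. Mech. Anal. \textbf{222} (2016).
\bibitem{kt} H. Koch and D. Tataru, \emph{Well-posedness for the Navier-Stokes equations}, Adv. Math. \textbf{157} (2001).
\bibitem{leilin} Z. Lei and F. Lin, \emph{Global mild solutions of Navier-Stokes equations}, Comm. Pure Appl. Math. \textbf{64} (2011).
\bibitem{leiren} Z. Lei and X. Ren, \emph{A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing}, arXiv:2611.41379.
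\bibitem{lls} J. Li, Y. Li and H.-Y. Sun, \emph{Quantitative global regularity for Navier-Stokes equations with odd viscosity on the cubic three-torus}, arXiv:2611.12862.
\bibitem{openai} OpenAI, \emph{Finite time blowup for Navier-Stokes}, manuscript, September 2026.
\bibitem{shirikyan} A. Shirikyan, \emph{Approximate controllability of three-dimensional Navier-Stokes equations}, Comm. Math. Phys. \textbf{266} (2006).
\end{thebibliography}

\end{document}
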